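\documentclass[a4paper,11pt,leqno]{article}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{rem}[defin]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{lemma}[defin]{Lemma}

\newcommand{\mc}{\mathcal}
\newcommand{\veps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}^{n-1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\def\d{\partial}
\allowdisplaybreaks

\title{\large\bfseries\textsc{Hyperbolic systems with Lipschitz coefficients and tame symmetrizers,\\
and Calder\'on's commutator theorem for definable multipliers}}
\author{Claude}
\date{Autonomous unpublished manuscript}

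\begin{document}
\maketitle

\subsubsection*{Abstract}
{\small We prove that a first order system with Lipschitz coefficients is well-posed in $L^2$ when it has a microlocal symmetrizer
which is merely Lipschitz continuous in $(t,x,\xi)$, provided its singularities in $\xi$ are tame, for instance semialgebraic of bounded
complexity. Nothing is assumed on the multiplicities. For real analytic families of systems, such as those arising from quasilinear
equations, any Lipschitz symmetrizer of the family can be replaced by a tame one. For these systems we thus remove the $W^{2,\infty}$
hypothesis from a theorem of M\'etivier. Zygmund and log-Lipschitz regularity lead to a finite loss of derivatives.
The main ingredient is an extension of Calder\'on's theorem: the commutator $[g(D),a]$ is bounded on $L^2$ for every Lipschitz function $a$
and every Lipschitz multiplier $g$ which is definable in an o-minimal structure.}

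\paragraph*{Mathematics Subject Classification (2020):}{\small 35L45 (primary); 35B45, 35L60, 42B20, 03C64 (secondary).}

\paragraph*{Keywords:}{\small hyperbolic systems with variable multiplicities, Lipschitz symmetrizer, Calder\'on commutator,
o-minimal structure, energy estimates.}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We study the Cauchy problem for the $m\times m$ first order system
\begin{equation} \label{eq:L}
Lu\,:=\,\d_tu+\sum_{j=1}^nA_j(t,x)\,\d_ju\,,\qquad (t,x)\in[0,T]\times\R^n\,,
\end{equation}
when the coefficients have little regularity and the eigenvalues of the symbol $A(t,x,\xi):=\sum_j\xi_jA_j(t,x)$ are allowed to cross.

\medbreak
For wave equations, the effect of the regularity of the coefficients is well documented. Lipschitz continuity in time gives well-posedness
in the energy space \cite{H-S}. Log-Lipschitz continuity gives well-posedness with a finite loss of derivatives \cite{C-DG-S,C-L},
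and this loss does occur \cite{Cic-C}. When the coefficients depend only on time, Tarama \cite{Tar} found that first differences can be
replaced by second differences in these conditions.

Colombini, Del Santo, Fanelli and M\'etivier \cite{CDFM-Z} extended Tarama's result to systems, by means of a symmetrizer made of a principal
part and a corrector. Their coefficients do not depend on $x$, and their eigenvalues have constant multiplicities, so that the
symmetrizer can be built from the spectral projectors. When eigenvalues cross, these projectors are in general discontinuous, and one
starts instead from the following notion.

\begin{defin} \label{d:symm}
A \emph{symmetrizer} for $L$ is a hermitian matrix $S(t,x,\xi)$, positively homogeneous of degree $0$ in $\xi\neq0$, bounded and
uniformly positive definite, such that $S(t,x,\xi)A(t,x,\xi)$ is hermitian.
\end{defin}

The existence of a symmetrizer is necessary for $L^2$ estimates \cite{I-P}, but it is not sufficient \cite{M-2014}. Beyond the
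symmetric systems of Friedrichs \cite{Fr}, there are two general sufficient conditions. Both require $S$ to be Lipschitz continuous in $(t,x)$.
\begin{itemize}
\item[(a)] The $A_j$'s are Lipschitz continuous and $S$ is \emph{smooth} in $\xi$; see \cite[Chapter 7]{M-2008}.
A log-Lipschitz version, with loss of derivatives, is proved in \cite{CDFM-LL}.
\item[(b)] The $A_j$'s belong to $W^{2,\infty}$ and $S$ is \emph{Lipschitz continuous} in $\xi\in\Sph$. This is a theorem of
M\'etivier \cite{M-2014}, who also showed that H\"older continuous symmetrizers are not enough.
\end{itemize}
Non-smooth symmetrizers cannot be avoided, even for polynomial families of systems. For instance, by \cite[Section 3.1]{M-2014}, the symbol
\begin{equation} \label{eq:example}
A(p,\xi)=\begin{pmatrix}\Omega&J\\0&2\Omega\end{pmatrix},\qquad
\Omega=\begin{pmatrix}\xi_1&p\,\xi_2\\p\,\xi_2&-\xi_1\end{pmatrix},\qquad
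J=\begin{pmatrix}p^2\xi_2&0\\0&0\end{pmatrix},
\end{equation}
has a Lipschitz symmetrizer $S(p,\xi)$ near $p=0$, but none of class $\mc C^1$.

It is asked in the introduction of \cite{CDFM-LL} whether the second derivatives in (b) are really needed. The question matters for
nonlinear problems, where the coefficients are functions of the solution. The uniqueness of Lipschitz solutions and the usual
blow-up criterion both rest on an estimate which involves one derivative of the coefficients only.

\medbreak
We prove here that Lipschitz coefficients and a Lipschitz symmetrizer are enough, as soon as the singularities of $S$ in $\xi$ are
\emph{tame}. This class contains smooth symmetrizers, semialgebraic symmetrizers of bounded complexity, and more generally any
subanalytic Lipschitz function of smooth symbols. The estimate has the same form as for symmetric systems: the Lipschitz norms enter
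only through their integral in time. If the coefficients are real analytic functions of a state $p(t,x)$, and the family $A(p,\xi)$ has
\emph{any} Lipschitz symmetrizer, then it also has a tame one. So, for such families, the second derivatives in (b) are never needed.
We also obtain a finite loss of derivatives under log-Lipschitz conditions, hence under Zygmund conditions, in all the variables $(t,x)$.

The proof has two parts. In the first one we localize at frequency $\lambda$ and freeze the symmetrizer on boxes of size about
$\lambda^{-1/2}$, which is the scale of the wave packets in \cite{M-2014}. As in \cite{CDFM-Z}, we add a corrector to the principal part.
Ours is a finite sum of products of functions of $(t,x)$ and Fourier multipliers, so it needs no symbolic calculus.
All the errors are then elementary, except for commutators
\begin{equation} \label{eq:intro-comm}
[g(D),a]\,,\qquad\mbox{with $g$ and $a$ Lipschitz continuous.}
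\end{equation}

The second part, which is the main one, is the $L^2$ boundedness of \eqref{eq:intro-comm}. For $g(\xi)=|\xi|$ this is the theorem of
Calder\'on \cite{Cal}, and for smooth symbols of order one it is due to Coifman and Meyer \cite{Co-Me}. For arbitrary Lipschitz
multipliers the estimate is false, as Frank \cite{Frank} has recently shown. We prove it for all Lipschitz multipliers which are definable in an
o-minimal structure. To this end we stratify the singular set of $g$, and we remove the strata one at a time, by a dyadic
decomposition with respect to the distance from each of them.

Near a curved stratum, this leads to a paraproduct whose symbol takes values in operators. Such paraproducts may be unbounded even if
the symbol is bounded \cite{Mei}, and Calder\'on's theorem itself fails in the operator-valued setting \cite{Ch-H}. Our observation is that
the values of this particular symbol commute asymptotically at large scales. That is enough to run the proof of the Carleson embedding
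by integration by parts, which is usually attributed to Uchiyama (see \cite{P-T-W}).

\medbreak
The statements are in Section \ref{s:results}. Section \ref{s:tools} contains the Fourier analysis, and the facts we need on definable sets.
In Section \ref{s:proof} we prove the commutator theorem, construct the symmetrizer and derive the energy estimates.
Section \ref{s:ql} applies them to quasilinear systems. A stratification lemma is proved in the Appendix.

\subsection*{Notations}
We write $z=(t,x)$ and $D=-i\nabla_x$. The symbol $|\cdot|$ stands for the euclidean norm of a vector and the operator norm of a matrix.
We denote by $(\cdot,\cdot)$ the scalar product of $L^2(\R^n)$, and by $\|\cdot\|$ both its norm and the norm of operators acting on it.
The spectrum of a function is the support of its Fourier transform in $x$. For a measurable set $E\subset\R^n$ we put $\Pi_E:=\mathbf 1_E(D)$.

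%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Basic definitions and main results} \label{s:results}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We fix an o-minimal structure on the real field (see \cite{vdD,vdD-M}), and we call \emph{definable} its sets, and the maps whose
graph is one of them. Two examples are enough for our applications: the semialgebraic sets, and the globally subanalytic sets. In the latter structure,
a function which is real analytic near a closed ball is definable on that ball. A family of maps $(F_q)_{q}$, indexed by a subset of a
euclidean space, is definable if the map $(q,\zeta)\mapsto F_q(\zeta)$ is.

\begin{defin} \label{d:tame}
A symmetrizer $S$ is \emph{tame} if there are a definable family of uniformly Lipschitz maps $F_q:\R^d\to\mc M_m(\C)$ and a bounded set
$\Psi\subset\mc C^{n+2}(\Sph;\R^d)$ with the following property: for each $z$ there exist $q$ and $\psi\in\Psi$ such that
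$S(z,\xi)=F_q(\psi(\xi))$ for all $\xi\in\Sph$.
\end{defin}

No regularity is required of $q$ and $\psi$ as functions of $z$. Smooth symmetrizers correspond to $F_q=\Id$, and definable ones
to $\psi(\xi)=\xi$. A tame symmetrizer is uniformly Lipschitz continuous on $\Sph$, and in general no better.

We always assume that
\begin{equation} \label{hyp:bound}
|A_j(z)|\leq K_0\qquad\mbox{ and }\qquad K_0^{-1}\,\Id\leq S(z,\xi)\leq K_0\,\Id\,.
\end{equation}
A constant is called \emph{structural} if it depends only on $n$, $m$, $K_0$, the family $(F_q)_q$ and the set $\Psi$.
The regularity in $z$ is measured by
$$
\mathsf d(z,z'):=\max\Bigl\{\max_j|A_j(z)-A_j(z')|\,,\ \sup_{\xi\neq0}|S(z,\xi)-S(z',\xi)|\Bigr\}\,.
$$

We first consider a Lipschitz condition which is integrable in time. We assume that, for some $\kappa\in L^1([0,T])$ with $\kappa\geq1$,
\begin{equation} \label{hyp:Lip}
\mathsf d\bigl((t,x),(t,x')\bigr)\leq\kappa(t)\,|x-x'|\,,\qquad
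\mathsf d\bigl((t,x),(t',x)\bigr)\leq\Bigl|\int_t^{t'}\kappa\,\Bigr|\,,
\end{equation}
the first inequality being required for almost every $t$.

\begin{thm} \label{th:Lip}
Assume that $L$ has a tame symmetrizer, and that \eqref{hyp:bound} and \eqref{hyp:Lip} hold. Then, for all $u_0\in L^2$ and
$f\in L^1([0,T];L^2)$, the Cauchy problem
$$
Lu=f\,,\qquad u_{|t=0}=u_0 \leqno{(C\!P)}
$$
has a unique solution $u\in L^\infty([0,T];L^2)$. This solution belongs to $\mc C([0,T];L^2)$ and, for a structural constant $C$,
\begin{equation} \label{est:main}
\|u(t)\|\leq C\,e^{C\int_0^t\kappa}\,\|u(0)\|+C\int_0^te^{C\int_\tau^t\kappa}\,\|Lu(\tau)\|\,d\tau\,.
\end{equation}
\end{thm}

Next, we weaken \eqref{hyp:Lip} to the log-Lipschitz condition: for some $K_1\geq1$,
\begin{equation} \label{hyp:LL}
\mathsf d(z,z')\leq K_1\,|z-z'|\,\log\Bigl(e+\frac1{|z-z'|}\Bigr)\,.
\end{equation}
It holds in particular if the $A_j$'s and $S(\cdot,\xi)$ are bounded in the Zygmund class $B^1_{\infty,\infty}$ of the variables $(t,x)$.

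\begin{thm} \label{th:LL}
Assume that $L$ has a tame symmetrizer, and that \eqref{hyp:bound} and \eqref{hyp:LL} hold. Let $0<s_0<s<1$. There is a constant $C$,
depending on $s_0$, $s$ and the structural data, such that the following holds with $\beta:=CK_1$ and $T^*:=\min\{T,(s-s_0)/\beta\}$.
For all $u_0$ and $f$ for which the right-hand side below is finite, $(C\!P)$ has a unique solution on $[0,T^*]$ for which the left-hand side is
finite, and
\begin{equation} \label{est:LL}
\sup_{0\leq t\leq T^*}\|u(t)\|_{H^{s-\beta t}}\leq C\Bigl(\|u_0\|_{H^s}+\int_0^{T^*}\|f(\tau)\|_{H^{s-\beta\tau}}\,d\tau\Bigr)\,.
\end{equation}
\end{thm}

For analytic families of systems, tameness need not be assumed.

\begin{thm} \label{th:family}
Let $P\subset\R^N$ be a compact definable set, and let $A_j:P\to\mc M_m(\C)$ be definable and Lipschitz continuous. For instance,
$P$ may be a finite union of closed balls, and the $A_j$'s real analytic near $P$. Assume that $\sum_j\xi_jA_j(p)$ has a symmetrizer
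which is Lipschitz continuous on $P\times\Sph$.

Then, for every Lipschitz map $p:[0,T]\times\R^n\to P$, the conclusions of Theorem \ref{th:Lip} hold for
$$
L_p:=\d_t+\sum_{j=1}^nA_j\bigl(p(t,x)\bigr)\,\d_j\,,\qquad\mbox{with}\quad\kappa(t)=1+\|\nabla_{t,x}p(t)\|_{L^\infty}
$$
and with $C$ independent of $p$. If $p$ is only log-Lipschitz, the conclusions of Theorem \ref{th:LL} hold.
\end{thm}

This applies to example \eqref{eq:example} with any small Lipschitz function $p(t,x)$, a case which is covered neither by (a) nor by (b).
All the previous statements depend on the following one.

\begin{thm} \label{th:comm}
Let $(F_q)_q$ be a definable family of uniformly Lipschitz functions $\R^d\to\R$, and let $\Psi$ be a bounded subset of
$\mc C^{n+2}_b(\R^n;\R^d)$. There is a constant $C$ such that
\begin{equation} \label{est:comm}
\bigl\|[g(D),a]u\bigr\|\leq C\,\|\nabla a\|_{L^\infty}\,\|u\|\qquad\mbox{for all } a\in W^{1,\infty}(\R^n),\ u\in H^1(\R^n)\,,
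\end{equation}
in each of the following cases:
\begin{itemize}
\item[(i)] $d=n$ and $g=F_q$ for some $q$;
\item[(ii)] $g=F_q\circ\psi$ for some $q$ and some $\psi\in\Psi$.
\end{itemize}
\end{thm}

For example, $g$ may be any semialgebraic norm, or the distance from any nonempty semialgebraic set.

\begin{rem}
Inequality \eqref{est:comm} does not hold with a constant depending only on $\|\nabla g\|_{L^\infty}$, see \cite[Theorem 5]{Frank}.
Accordingly, our method says nothing about an arbitrary Lipschitz symmetrizer $S(t,x,\xi)$ of a single system with Lipschitz coefficients.
In Theorem \ref{th:family} it is essential for the proof that the symmetrizer exists for all the states $p\in P$.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Tools} \label{s:tools}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We begin with elementary properties of commutators. Then we show how to localize them away from the zero set of a smooth map.
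The last subsection concerns definable sets.

\subsection{Littlewood-Paley theory and commutators}

Let $\chi\in\mc C^\infty_0(B(0,2))$ be radial, nonincreasing in $|\xi|$, and equal to $1$ on $B(0,1)$. We set $\Delta_0:=\chi(D)$ and
$\Delta_\nu:=\chi(2^{-\nu}D)-\chi(2^{1-\nu}D)$ for $\nu\geq1$. Then $\|u\|_{H^s}^2\sim\sum_\nu4^{\nu s}\|\Delta_\nu u\|^2$
(see \cite[Chapter 2]{B-C-D}).

The theorem of Coifman and Meyer \cite{Co-Me} states that $\|[g(D),a]\|\leq C\|a\|_{W^{1,\infty}}$, uniformly for $g$ in a bounded subset of
the symbol class $S^1_{1,0}$. Applying it to $\sum_\nu\pm\Delta_\nu\d_j$ and averaging over the signs, we get
\begin{equation} \label{est:CM}
\sum_{\nu\geq0}\bigl\|[a,\Delta_\nu\d_j]u\bigr\|^2\leq C\,\|a\|_{W^{1,\infty}}^2\,\|u\|^2\,.
\end{equation}

We call a function $a$ \emph{admissible} if it is real, bounded, and $\|\nabla a\|_{L^\infty}\leq1$. For $r>0$, the function $a^r:=\chi(2D/r)a$
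is then real, has its spectrum in $B(0,r)$, and satisfies
\begin{equation} \label{est:a^r}
\|\nabla a^r\|_{L^\infty}\leq C\,,\qquad\|a-a^r\|_{L^\infty}\leq C/r\,.
\end{equation}
In particular,
\begin{equation} \label{est:far}
\|\Pi_E\,a\,\Pi_{E'}\|\leq C/\dist(E,E')\,.
\end{equation}

If $g$ is bounded on $E$, we define the seminorm
$$
\mc N(g;E):=\sup_{a\ \mathrm{admissible}}\bigl\|\Pi_E\,[g(D),a]\,\Pi_E\bigr\|\,,\qquad\mc N(g):=\mc N(g;\R^n)\,.
$$
It depends only on the restriction of $g$ to $E$, it increases with $E$, and it vanishes on constants. It does not change if $g$ and $E$ are
replaced by $r^{-1}g(\xi_0+r\,\cdot)$ and $r^{-1}(E-\xi_0)$. Moreover,
\begin{equation} \label{est:Leibniz}
\mc N(gh)\leq\|g\|_{L^\infty}\,\mc N(h)+\|h\|_{L^\infty}\,\mc N(g)\,.
\end{equation}

\begin{lemma} \label{l:elem}
The following inequalities hold for all $r>0$.
\begin{itemize}
\item[(i)] $\displaystyle\mc N(g;E)\leq C\Bigl(r^{-1}\|g\|_{L^\infty(E)}+\sup_{\xi\in E}\mc N\bigl(g;E\cap B(\xi,r)\bigr)\Bigr)$.
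\item[(ii)] $\displaystyle\mc N(g)\leq C\max_{|\alpha|\leq n+2}r^{|\alpha|-1}\|\d^\alpha g\|_{L^\infty}$.
\item[(iii)] Let $\phi\in\mc C^\infty_0(\R^n)$ and $\phi_\alpha(x):=\phi(x/r-\alpha)$ for $\alpha\in\Z^n$. If $G\in W^{1,\infty}$, then
$$
\sum_\alpha\bigl\|[G(D),\phi_\alpha]v\bigr\|^2\leq C_\phi\,r^{-2}\,\|\nabla G\|_{L^\infty}^2\,\|v\|^2\,.
$$
\end{itemize}
\end{lemma}

\begin{proof}
(i) By \eqref{est:a^r}, replacing $a$ by $a^{r/4}$ produces an error bounded by $Cr^{-1}\|g\|_{L^\infty(E)}$. Let $E_\alpha$ be the intersections of $E$ with the cubes of
a grid of diameter $r/4$. The operator $\Pi_{E_\alpha}[g(D),a^{r/4}]\Pi_{E_\gamma}$ vanishes unless $\dist(E_\alpha,E_\gamma)\leq r/4$.
In that case $E_\alpha\cup E_\gamma\subset B(\xi,r)$ for any $\xi\in E_\alpha$. Each index interacts with a bounded number of others, and (i) follows.

(ii) We may take $r=1$. By (i) and a cut-off, we may also suppose that $g$ is supported in a ball of radius $2$. If its derivatives up to order
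$n+2$ are bounded by $1$, the kernel of $[g(D),a]$ is bounded by $C(1+|x-x'|)^{-n-1}$, which is integrable.

(iii) Any finite sum $h=\sum\pm\phi_\alpha$ satisfies $\mc N(h)\leq C_\phi/r$, by (ii). The Fourier transform exchanges multipliers and multiplications,
so $\|[G(D),h]\|\leq C_\phi\,r^{-1}\|\nabla G\|_{L^\infty}$. It remains to average over the signs.
\end{proof}

\subsection{Dyadic decomposition around the zeros of a smooth map} \label{ss:curved}

In this subsection $a$ is admissible, and $b=(b_1,\ldots,b_d):\R^n\to\R^d$ satisfies
\begin{equation} \label{hyp:b}
\|\d^\alpha b\|_{L^\infty}\leq1\qquad\mbox{for }|\alpha|\leq n+2\,.
\end{equation}
We assume nothing on the rank of its differential. Constants depend only on $n$ and $d$.

The operators $B_k:=b_k(D)$ are bounded, self-adjoint, and commute with each other. We write $|B|:=|b|(D)$ and, for $y\in\R^d$,
$$
W(y):=e^{iy\cdot B}\,a\,e^{-iy\cdot B}-a\,.
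$$
By Lemma \ref{l:elem}(ii) we have $\|[B_k,a]\|\leq C$, so that $\|W(y)\|\leq C|y|$. The next lemma improves on the resulting bound $CR^2$ for the
commutator of two such operators.

\begin{lemma} \label{l:almost}
If $R\geq1$ and $|y|,|y'|\leq R$, then $\bigl\|[W(y),W(y')]\bigr\|\leq C\,R^{3/2}$.
\end{lemma}

\begin{proof}
Set $r:=R^{-1/2}$. Replacing $a$ by $a^r$ changes $W(y)$ and $W(y')$ by $O(R^{1/2})$, hence their commutator by $O(R^{3/2})$. After this replacement, the
commutator moves frequencies by at most $2r$. By almost orthogonality, it is enough to estimate it on functions with spectrum in a ball $B(\xi_0,r)$.
Its action on such functions involves only the values of $b$ on $B(\xi_0,3r)$.

We can therefore replace $b$ by $\ell+h$, where $\ell$ is the first order Taylor polynomial of $b$ at $\xi_0$ and
$h(\xi):=\chi\bigl((\xi-\xi_0)/3r\bigr)\,(b-\ell)(\xi)$. Since $|\d^\alpha h|\leq Cr^{2-|\alpha|}$, Lemma \ref{l:elem}(ii) gives $\mc N(h_k)\leq Cr$.

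Conjugation by $e^{iy\cdot\ell(D)}$ transforms $a^r$ into a translate $a^r(\cdot+x_y)$, with $|x_y|\leq CR$. A further conjugation by $e^{iy\cdot h(D)}$
changes this translate by an operator of norm at most $C|y|r\leq CR^{1/2}$. Thus
$$
W(y)=\bigl(a^r(\cdot+x_y)-a^r\bigr)+O(R^{1/2})\,,
$$
and the same holds for $y'$. The two leading terms have norm $O(R)$, and they commute because they are multiplication operators.
\end{proof}

For $j\in\N$, let $P_j$ and $Q_j$ be the projections $\Pi_E$ associated with the sets $\{2^{-j-1}<|b|\leq2^{-j}\}$ and $\{|b|\leq2^{-j}\}$ respectively.
Since $b$ is Lipschitz continuous, \eqref{est:far} gives
\begin{equation} \label{est:PaQ}
\|P_j\,a\,Q_{j+2}\|\leq C\,2^j\,.
\end{equation}
The ranges of the $Q_j$'s are nested, so these bounds cannot be summed by orthogonality. The following Carleson-type estimate shows that they can be
summed nevertheless.

\begin{prop} \label{p:Carleson}
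For all $v\in L^2$, one has $\displaystyle\ \sum_{j\geq0}4^{-j}\,\|P_j\,a\,Q_{j+2}v\|^2\leq C\,\|v\|^2$.
\end{prop}

\begin{proof}
Let $G_\tau$ be the heat kernel of $\R^d$, so that $\int G_\tau(y)e^{iy\cdot B}dy=e^{-\tau|B|^2}$. For $\tau\geq1$, set $w=w_\tau:=e^{-\tau|B|^2}v$.

\smallbreak
\textit{(i) A square function estimate.} Put $X_k:=iB_k$, and fix $l\in\{1,\ldots,d\}$. Note that $\d_{y_k}W=[X_k,a+W]$. Integrating by parts, we can define
\begin{align*}
M&:=\Bigl[X_l\,,\int G_\tau(y)\bigl(a+W(y)\bigr)dy\Bigr]=-\int\d_lG_\tau(y)\,W(y)\,dy\,,\\
N_k&:=[X_k,M]=\int\d_k\d_lG_\tau(y)\,W(y)\,dy\,.
\end{align*}
These operators are self-adjoint, and $\d_\tau M=\sum_k[X_k,N_k]$. From $\|W(y)\|\leq C|y|$ and Lemma \ref{l:almost}, applied with $R=1+|y|+|y'|$, we obtain
\begin{equation} \label{est:MN}
\|M\|\leq C\,,\qquad\|N_k\|\leq C\,\tau^{-1/2}\,,\qquad\bigl\|[N_k,M]\bigr\|\leq C\,\tau^{-3/4}\,.
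\end{equation}
As $\d_\tau w=\sum_kX_k^2w$, we have $\d_\tau(Mw)=\sum_k\bigl(X_k^2Mw-2N_kX_kw\bigr)$. Hence
$$
\frac12\,\d_\tau\|Mw\|^2=-\sum_k\|X_kMw\|^2-2\sum_k\Re\bigl(X_kw,N_kMw\bigr)\,.
$$
We insert the identities $X_kMw=N_kw+MX_kw$ and $N_kMw=MN_kw+[N_k,M]w$. By \eqref{est:MN} and Young's inequality,
$$
\frac12\,\d_\tau\|Mw\|^2\leq-\frac14\sum_k\|N_kw\|^2+C\,\bigl\||B|w\bigr\|^2+C\,\tau^{-3/2}\,\|v\|^2\,.
$$
Since $\int_0^\infty\||B|w_\tau\|^2d\tau\leq\|v\|^2/2$, it follows that $\int_1^\infty\|N_kw_\tau\|^2d\tau\leq C\|v\|^2$. Taking $k=l$ and summing over $l$, we find
\begin{equation} \label{est:square}
\int_1^\infty\|H_\tau w_\tau\|^2\,d\tau\leq C\,\|v\|^2\,,\qquad\mbox{where}\quad H_\tau:=\int\Delta G_\tau(y)\,e^{iy\cdot B}a\,e^{-iy\cdot B}\,dy\,.
\end{equation}
Moreover $\|H_\tau\|\leq C\tau^{-1/2}$.

\smallbreak
\textit{(ii) Passing to sharp cut-offs.} Let $\omega(r):=\min\{r,1/r\}$, with $\omega(0)=0$, and $\sigma_j:=\|\omega(2^j|B|)v\|$. Then $\sum_j\sigma_j^2\leq C\|v\|^2$.
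For $4^j\leq\tau\leq4^{j+1}$, a comparison of the symbols gives
$$
\|w_\tau-Q_{j+2}v\|\leq C\sigma_j\qquad\mbox{ and }\qquad\bigl\|(e^{-iy\cdot B}-1)Q_{j+2}v\bigr\|\leq|y|\,2^{-j}\sigma_j\,.
$$
Now we write
$$
P_jH_\tau Q_{j+2}v=-|B|^2e^{-\tau|B|^2}P_j\,a\,Q_{j+2}v+\int\Delta G_\tau(y)\,e^{iy\cdot B}\,P_j\,a\,Q_{j+2}\,(e^{-iy\cdot B}-1)v\,dy\,.
$$
The norm of the left-hand side is at most $\|H_\tau w_\tau\|+C2^{-j}\sigma_j$. By \eqref{est:PaQ} and the bound $\int|y||\Delta G_\tau|\,dy\leq C2^{-j}$, the norm of the integral is at most
$C2^{-j}\sigma_j$. Finally, $|B|^2e^{-\tau|B|^2}\geq c\,4^{-j}$ on the range of $P_j$. Therefore
$$
4^{-j}\,\|P_j\,a\,Q_{j+2}v\|\leq C\,\|H_\tau w_\tau\|+C\,2^{-j}\sigma_j\,.
$$
We square this inequality, integrate it over $[4^j,4^{j+1}]$, and sum over $j$. The result follows from \eqref{est:square}.
\end{proof}

As a consequence, a multiplier which is dominated by $|b|$ needs to be tested only on balls which stay away from the zeros of $b$.

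\begin{prop} \label{p:loc}
Let $0<\veps\leq1$, and let $g$ be a real function such that $|g|\leq|b|$ on $E$. Then
$$
\mc N(g;E)\leq C\Bigl(\veps^{-1}+\sup_{\xi\in E,\ b(\xi)\neq0}\mc N\bigl(g;E\cap B(\xi,\veps|b(\xi)|)\bigr)\Bigr)\,.
$$
\end{prop}

\begin{proof}
We set $g=0$ outside $E$, and $P_\infty:=\Pi_{\{b=0\}}$. Let $v=\Pi_Ev$ and $w=\Pi_Ew$. By density, we may suppose that only finitely many of the $P_jv$ and $P_jw$ are nonzero. We split
$$
\bigl([g(D),a]v,w\bigr)=\sum_{j,k\in\N\cup\{\infty\}}\bigl([g(D),a]P_kv,P_jw\bigr)\,.
$$
The term $j=k=\infty$ vanishes, because $g(D)P_\infty=0$.

The terms with $j$ finite and $j+2\leq k\leq\infty$ add up to
$$
\sum_j\bigl(P_j\,a\,Q_{j+2}v,\,g(D)P_jw\bigr)-\sum_j\sum_{l\geq2}\bigl(P_j\,a\,P_{j+l}\,g(D)v,\,P_jw\bigr)\,.
$$
Since $\|g(D)P_jw\|\leq2^{-j}\|P_jw\|$, the first sum is $O(\|v\|\|w\|)$ by Proposition \ref{p:Carleson}. By \eqref{est:PaQ}, the second one is bounded by
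$C\sum_{j,l}2^{-l}\|P_{j+l}v\|\|P_jw\|\leq C\|v\|\|w\|$. The terms with $k$ finite and $j\geq k+2$ are treated in the same way, because $[g(D),a]$ is skew-adjoint.

In the remaining terms, $j$ and $k$ are finite and $|j-k|\leq1$. Their sum is bounded by $3\|v\|\|w\|\sup_j\mc N(g;E_j)$, where
$E_j:=E\cap\{2^{-j-2}<|b|\leq2^{-j}\}$. We conclude by applying Lemma \ref{l:elem}(i) to $E_j$, with $r=\veps2^{-j-2}$.
\end{proof}

\subsection{Definable sets}

The next statement is a weak form of the $\Lambda_p$-regular stratification of Kurdyka and Paw\l ucki \cite{K-P}. Since we need it for families,
we give its proof in the Appendix.

\begin{lemma} \label{l:strat}
Let $(F_q)_q$ be a definable family of $1$-Lipschitz functions on $\R^d$, and let $k\geq1$. There are constants $J_0$ and $C_0$ such that, for each $q$,
the space $\R^d$ is the union of sets $V_1,\ldots,V_J$, with $J\leq J_0$, having the following properties.
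\begin{itemize}
\item[(a)] $\overline{V_i}\setminus V_i\subset V_1\cup\ldots\cup V_{i-1}$.
\item[(b)] After a permutation of the coordinates, $V_i$ is the graph $\{\zeta''=\varphi(\zeta'),\ \zeta'\in U\}$ of a map defined on an open set $U\subset\R^l$, where
$0\leq l\leq d$. The map $\Phi:=\bigl(\varphi,F_q(\cdot,\varphi(\cdot))\bigr)$ is of class $\mc C^k$, and
$$
|\d^\alpha\Phi(\zeta')|\leq C_0\,r^{1-|\alpha|}\qquad\mbox{whenever } B(\zeta',r)\subset U\mbox{ and }1\leq|\alpha|\leq k\,.
$$
\end{itemize}
\end{lemma}

Here $V_i$ is a point if $l=0$, and an open set if $l=d$. We shall also use, for Theorem \ref{th:family} and its application only, the
selection theorem of Parusi\'nski and Rainer \cite{P-R}.

\begin{thm}[\cite{P-R}] \label{th:PR}
Let $X$ be a definable subset of a euclidean space, and let $(\mc A_x)_{x\in X}$ be a definable family of affine subspaces of $\R^l$. If there is a
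Lipschitz map $\sigma:X\to\R^l$ with $\sigma(x)\in\mc A_x$ for all $x$, then there is a definable Lipschitz map with the same property.
\end{thm}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the main results} \label{s:proof}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The commutator theorem}

\begin{proof}[Proof of Theorem \ref{th:comm}]
After multiplications and dilations by constants, we may assume that the $F_q$'s and the elements of $\Psi$ are $1$-Lipschitz, and that the derivatives of order
$1,\ldots,n+2$ of the latter are bounded by $1$. Let $\psi$ be any map, bounded or not, with these two properties. Let $F=F_q$ and $g=F\circ\psi$. We claim that
\begin{equation} \label{est:unit}
\mc N\bigl(g;B(\xi_0,1)\bigr)\leq C\qquad\mbox{for all }\xi_0\in\R^n\,,
\end{equation}
with $C$ independent of $q$ and $\psi$. This implies case (ii), by Lemma \ref{l:elem}(i) applied to the bounded function $g-F(0)$.
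For case (i), we apply \eqref{est:unit} to $\psi=\Id$ and to the definable family $\bigl(r^{-1}F_q(r\,\cdot)\bigr)_{q,r}$. This gives $\mc N(F_q;B(0,r))\leq C$ for all $r>0$,
and we let $r\to\infty$.

Let $V_1,\ldots,V_J$ be given by Lemma \ref{l:strat} with $k=n+2$. Set $Z_i:=V_1\cup\ldots\cup V_i$ and $Z_0:=\emptyset$. We prove, by descending induction on $i$, that
$$
\mc N\bigl(g;B(\xi_0,r)\bigr)\leq C_i\qquad\mbox{whenever }\ 0<r\leq1\ \mbox{ and }\ \dist\bigl(\psi(\xi_0),Z_i\bigr)\geq2r\,. \leqno{(H_i)}
$$
Statement $(H_J)$ is empty, since $Z_J=\R^d$, and $(H_0)$ contains \eqref{est:unit}. Assume that $(H_i)$ holds for some $i\geq1$.

\smallbreak
\textit{(i) Reductions.} Let $\Lambda\geq2$ be a large constant, to be chosen in terms of $C_0$ and $d$. We apply Lemma \ref{l:elem}(i) to $g-g(\xi_0)$, with radius $r/\Lambda$.
It shows that, in order to prove $(H_{i-1})$, it is enough to consider balls such that $\dist(\psi(\xi_0),Z_{i-1})\geq\Lambda r$.

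If also $\dist(\psi(\xi_0),V_i)\geq2r$, then $(H_i)$ applies. Otherwise, we pick $\zeta_0\in V_i$ with $|\psi(\xi_0)-\zeta_0|<2r$, and we replace $\psi$ and $F$ by
$$
r^{-1}\bigl(\psi(\xi_0+r\,\cdot)-\zeta_0\bigr)\qquad\mbox{ and }\qquad r^{-1}\bigl(F(\zeta_0+r\,\cdot)-F(\zeta_0)\bigr)\,,
$$
transforming the sets $V_j$ accordingly. As $r\leq1$, this preserves the bounds on $\psi$, the conclusions of Lemma \ref{l:strat}, and $(H_i)$. So we may assume that the ball is $E=B(0,1)$, and that
$$
0\in V_i\,,\qquad F(0)=0\,,\qquad|\psi(0)|<2\,,\qquad\dist\bigl(\psi(0),Z_{i-1}\bigr)\geq\Lambda\,.
$$

\smallbreak
\textit{(ii) The set $V_i$ is a smooth graph at this scale.} Write $V_i$ as the graph of $\varphi$ over $U$, and let $B(0,R)$ be the largest ball centred at $0$ and contained in $U$. On this ball
$\varphi$ is $C$-Lipschitz. If $R$ is finite, $\varphi$ has a limit at a point of $\d U\cap\d B(0,R)$. This gives a point of $\overline{V_i}\setminus V_i\subset Z_{i-1}$ of norm at most $CR$,
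whence $CR\geq\Lambda-2$. We choose $\Lambda$ so large that this forces $R\geq5$. Since $\Phi(0)=0$, the map $\Phi$ is then bounded in $\mc C^{n+2}(B(0,4))$.

\smallbreak
\textit{(iii) Removing $V_i$.} Write $\psi=(\psi',\psi'')$, and note that $\psi(B(0,2))\subset B(0,4)$. The functions
$$
b:=\chi\cdot\bigl(\psi''-\varphi(\psi')\bigr)\qquad\mbox{ and }\qquad g_0:=\chi\cdot F\bigl(\psi',\varphi(\psi')\bigr)
$$
are bounded in $\mc C_b^{n+2}(\R^n)$. (If $l=0$, they are $b=\chi\psi$ and $g_0=0$.) By Lemma \ref{l:elem}(ii), $\mc N(g_0)\leq C$. If $l=d$, then $g=g_0$ on $E$ and we are done.

If $l<d$, then $|g-g_0|\leq|b|$ on $E$, because $F$ is $1$-Lipschitz. The map $\zeta''-\varphi(\zeta')$ is bounded and Lipschitz on $B(0,4)$, and vanishes on $V_i$. As $\psi(E)\subset B(0,3)$, we get
$$
|b(\xi)|\leq C\min\bigl\{1,\dist(\psi(\xi),V_i)\bigr\}\qquad\mbox{for }\xi\in E\,.
$$
We also have $\dist(\psi(\xi),Z_{i-1})\geq1$ on $E$. Hence, for a small constant $\veps$, statement $(H_i)$ applies to every ball $B(\xi,\veps|b(\xi)|)$ with $\xi\in E$ and $b(\xi)\neq0$.
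On these balls the seminorm of $g-g_0$ is at most $C_i+C$. We divide $b$ and $g-g_0$ by a constant, so that \eqref{hyp:b} holds, and we apply Proposition \ref{p:loc}. This gives
$\mc N(g;E)\leq C(1+C_i)$, which proves $(H_{i-1})$.

There are at most $J_0$ steps, so the final constant is independent of $q$ and $\psi$.
\end{proof}

\subsection{Construction of the symmetrizer} \label{ss:symm}

In this subsection and the next one, $S$ is tame, \eqref{hyp:bound} holds, and constants are structural unless otherwise stated.
Theorems \ref{th:Lip} and \ref{th:LL} will both follow from an estimate at a single frequency.

\begin{prop} \label{p:block}
Let $\lambda\geq1$, $\eta\geq0$, and let $\kappa\in L^1([0,T])$ satisfy $\kappa\geq\max\{1,\lambda\eta\}$. Assume that $\mathsf d\leq\varrho+\eta$, where $\varrho$ is a
pseudo-distance on $[0,T]\times\R^n$ which satisfies the two inequalities \eqref{hyp:Lip} in place of $\mathsf d$. Then estimate \eqref{est:main} holds for every
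$v\in W^{1,1}([0,T];L^2)$ with spectrum in $\{\lambda/2\leq|\xi|\leq2\lambda\}$.
\end{prop}

Here we construct the energy. The proposition is proved in Subsection \ref{ss:energy}.

\paragraph{The boxes.} Starting from $t=0$, we cut $[0,T]$ into finitely many consecutive closed intervals $I$ such that $|I|\int_I\kappa=1/\lambda$. For the last one we only require
$|I|\int_I\kappa\leq1/\lambda$. With each interval we associate the numbers
$$
K:=\frac1{|I|}\int_I\kappa\,,\qquad\rho:=(K\lambda)^{-1/2}\,,\qquad\delta=\delta_I:=(K/\lambda)^{1/2}\,.
$$
They satisfy
\begin{equation} \label{eq:scales}
K\rho=\frac1{\lambda\rho}=\delta\,,\qquad\delta^2\lambda=K\,,\qquad\eta\leq\delta^2\,,\qquad|I|\leq\rho\,,\qquad\int_I\kappa\leq\delta\,.
\end{equation}
The last two relations are equalities, except perhaps for the last interval. We call $I$ \emph{good} if $\delta\leq\delta_0$, where $\delta_0\leq1$ is a small constant to be fixed below.

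Let $I$ be good. Choose a real $\phi\in\mc C_0^\infty(\,]-1,1[^n)$ such that $\sum_{\alpha\in\Z^n}\phi(x-\alpha)^2=1$. We set
$$
\phi_\alpha(x):=\phi(x/\rho-\alpha)\,,\qquad\mc Q_\alpha:=\rho\alpha+[-\rho,\rho]^n\,,
$$
and we pick a point $z_\alpha$ in the box $I\times\mc Q_\alpha$. Two points of this box can be joined through a time $t\in I$ at which $\kappa(t)\leq K$. Thus
\begin{equation} \label{est:osc}
\mathsf d\leq\varrho+\eta\leq2\int_I\kappa+CK\rho+\eta\leq C\delta\qquad\mbox{on }\ I\times\mc Q_\alpha\,.
\end{equation}

\paragraph{Separation of variables in a box.} We regard $\mathbf A=(A_1,\ldots,A_n)$ as a map into a real vector space of dimension $2nm^2$. Consider the bounded set of quotients
$$
\frac{\mathbf A(z)-\mathbf A(z')}{\varrho(z,z')+\eta}\,,\qquad z,z'\in I\times\mc Q_\alpha\,,\quad\varrho(z,z')+\eta>0\,.
$$
As in Auerbach's lemma, we choose among them a basis $(\mathbf B_k)_k$ of their linear span whose determinant is, in absolute value, at least half of the supremum over all such bases.
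(The basis is empty if $\mathbf A$ is constant in the box.) By Cramer's rule, the coordinates of every quotient lie in $[-2,2]$. Therefore, in the box,
$$
\mathbf A(z)=\mathbf A(z_\alpha)+\sum_kc_k(z)\,\mathbf B_k\,,\qquad c_k(z_\alpha)=0\,,\qquad|c_k(z)-c_k(z')|\leq2\bigl(\varrho(z,z')+\eta\bigr)\,.
$$
Put $a_k(z):=\inf_{z'}\bigl(c_k(z')+2\varrho(z,z')\bigr)$, the infimum being taken over the box. Then $c_k-2\eta\leq a_k\leq c_k$, and $a_k$ is $2$-Lipschitz for $\varrho$.
We extend $a_k$ to $I\times\R^n$ by composing it with the nearest point projection onto $\mc Q_\alpha$. The real functions so obtained satisfy
\begin{equation} \label{est:a_k}
|a_k|\leq C\delta\,,\qquad\|\nabla_xa_k(t)\|_{L^\infty}\leq2\kappa(t)\,,\qquad\|a_k(t)-a_k(t')\|_{L^\infty}\leq2\Bigl|\int_t^{t'}\kappa\Bigr|\,.
\end{equation}
Setting $A^0(\xi):=A(z_\alpha,\xi)$ and $B_k(\xi):=\sum_j\xi_j(\mathbf B_k)_j$, we have $|B_k(\xi)|\leq C|\xi|$ and
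\begin{equation} \label{eq:separ}
A(z,\xi)=A^0(\xi)+\sum_ka_k(z)\,B_k(\xi)+O\bigl(\delta^2|\xi|\bigr)\qquad\mbox{on }\ I\times\mc Q_\alpha\,.
\end{equation}

\paragraph{Principal part and corrector.} Fix $\theta\in\mc C^\infty_0(\R^n\setminus\{0\})$, with $0\leq\theta\leq1$ and $\theta=1$ for $1/2\leq|\xi|\leq2$. Let $z_k$, $z_k'$ be the points which define the quotient $\mathbf B_k$. We set
$$
S^0_\alpha(\xi):=\theta^2(\xi/\lambda)\,S(z_\alpha,\xi)\,,\qquad
\Sigma_k(\xi):=\theta^2(\xi/\lambda)\,\frac{S(z_k,\xi)-S(z'_k,\xi)}{\varrho(z_k,z_k')+\eta}\,.
$$
These matrices are hermitian, with $|\nabla_\xi S^0_\alpha|\leq C/\lambda$ and $|\Sigma_k|\leq1$. From now on we identify functions of $\xi$ with Fourier multipliers.
The symmetrizer of the box is the self-adjoint operator
$$
\mc S_\alpha(t):=S^0_\alpha+S^1_\alpha(t)\,,\qquad S^1_\alpha:=\frac12\sum_k\bigl(a_k\Sigma_k+\Sigma_ka_k\bigr)\,.
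$$
Note that $\|S^1_\alpha\|\leq C\delta$.

\begin{lemma} \label{l:box}
For almost every $t\in I$, and all $w\in H^1$ supported in $\mc Q_\alpha$,
$$
\Bigl|\Re\Bigl(\mc S_\alpha\sum_jA_j\d_jw\,,\,w\Bigr)\Bigr|\leq C\bigl(\kappa(t)+K\bigr)\|w\|^2+C\,\delta^2\,\|\nabla w\|\,\|w\|\,.
$$
\end{lemma}

\begin{proof}
We drop the index $\alpha$ from $S^0_\alpha$ and $S^1_\alpha$. By \eqref{eq:separ}, we may replace $\sum_jA_j\d_j$ by $i(A^0+\sum_ka_kB_k)$. The norm of $S^1\sum_ka_kB_kw$ is at most $C\delta^2\|\nabla w\|$, and the matrix
$S^0A^0$ is hermitian. It remains to bound the imaginary part of $(T_kw,w)$, where
$$
T_k:=S^0a_kB_k+\tfrac12(a_k\Sigma_k+\Sigma_ka_k)A^0\,.
$$
With $Y_k:=S^0B_k+\Sigma_kA^0$, we have the identity
\begin{equation} \label{eq:T_k}
T_k=\tfrac12(a_kY_k+Y_ka_k)+\tfrac12[S^0B_k,a_k]+S^0[a_k,B_k]+\tfrac12\Sigma_k[a_k,A^0]\,.
\end{equation}
The last two terms have norm at most $C\kappa(t)$, because $B_k$ and $A^0$ are first order differential operators.

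The matrix $\theta^2(\xi/\lambda)S(z_k,\xi)B_k(\xi)+\Sigma_k(\xi)A(z_k',\xi)$ is a real multiple of $(SA)(z_k,\xi)-(SA)(z_k',\xi)$, so it is hermitian. By \eqref{est:osc}, it differs from $Y_k$ by
$O(\delta\lambda)$. Hence the skew-adjoint part of the first term in \eqref{eq:T_k} has norm at most $C\delta^2\lambda=CK$.

Finally, the entries of $S^0B_k$ are linear combinations, with bounded coefficients, of the entries of $\xi_j\,\theta^2(\xi/\lambda)S(z_\alpha,\xi)$. Their seminorm $\mc N$ does not depend on $\lambda$,
so let $\lambda=1$. On the support of $\theta$ we have $S(z_\alpha,\cdot)=F_q\circ\widetilde\psi$, where $\widetilde\psi$ is the product of $\psi(\xi/|\xi|)$ by a fixed cut-off function.
By Theorem \ref{th:comm}(ii) and \eqref{est:Leibniz}, these seminorms are bounded. Thus $\|[S^0B_k,a_k]\|\leq C\kappa(t)$.
\end{proof}

\subsection{Energy estimates} \label{ss:energy}

\begin{proof}[Proof of Proposition \ref{p:block}]
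For $t\in I$, we define
$$
\mc E_I(t):=\sum_\alpha\bigl(\mc S_\alpha(t)\,\phi_\alpha v(t),\phi_\alpha v(t)\bigr)\quad\mbox{if $I$ is good,}\qquad\mc E_I(t):=\|v(t)\|^2\quad\mbox{otherwise.}
$$

\smallbreak
\textit{(i) Equivalence with the $L^2$ norm.} Let $I$ be good. Clearly $\mc E_I\leq C\|v\|^2$. Since $\theta(D/\lambda)v=v$, Lemma \ref{l:elem}(iii) and \eqref{eq:scales} give
$$
\mc E_I\geq K_0^{-1}\sum_\alpha\|\theta(D/\lambda)\phi_\alpha v\|^2-C\delta\|v\|^2\geq(K_0^{-1}-C\delta)\|v\|^2\,.
$$
We fix $\delta_0$ so that $\mc E_I\sim\|v\|^2$.

\smallbreak
\textit{(ii) Variation inside an interval.} Let $I$ be good. By \eqref{est:a_k}, $\mc E_I$ is absolutely continuous, and the dependence of the $\mc S_\alpha$'s on time contributes at most
$C\kappa(t)\|v\|^2$ to its derivative. The functions $w_\alpha:=\phi_\alpha v$ satisfy
$$
\d_tw_\alpha=-\sum_jA_j\d_jw_\alpha+\phi_\alpha Lv+\sum_j(\d_j\phi_\alpha)A_jv\,.
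$$
Since $1/\rho\leq\lambda$, we have $\sum_\alpha\|\nabla w_\alpha\|^2\leq C\lambda^2\|v\|^2$. By Lemma \ref{l:box}, the first term contributes at most $C(\kappa+K)\|v\|^2$. The second one contributes
$C\|Lv\|\|v\|$. The third one, combined with the correctors $S^1_\alpha$, contributes $C\delta\rho^{-1}\|v\|^2=CK\|v\|^2$. We are left with
$$
2\sum_j\Re\bigl(\mc R_jA_jv,v\bigr)\,,\qquad\mc R_j:=\sum_\alpha\phi_\alpha\,S^0_\alpha\,(\d_j\phi_\alpha)\,.
$$
As $\sum_\alpha\phi_\alpha\d_j\phi_\alpha=0$, for each $\gamma\in\Z^n$ we can write
$$
\phi_\gamma\mc R_j=\phi_\gamma\sum_{|\alpha-\gamma|_\infty\leq1}\Bigl(\phi_\alpha\,[S^0_\alpha,\d_j\phi_\alpha]+\phi_\alpha(\d_j\phi_\alpha)\bigl(S^0_\alpha-S^0_\gamma\bigr)\Bigr)\,.
$$
By Lemma \ref{l:elem}(iii) and \eqref{est:osc}, this operator has norm at most $C(\lambda^{-1}\rho^{-2}+\delta\rho^{-1})\leq CK$. Moreover, by the definition of $\mc R_j$, the function $\phi_\gamma\mc R_jh$ depends
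only on the restriction of $h$ to $\rho\gamma+[-2\rho,2\rho]^n$. Summing the squares over $\gamma$, we obtain $\|\mc R_j\|\leq CK$.

If $I$ is not good, we simply use $\|\sum_jA_j\d_jv\|\leq C\lambda\|v\|$, and we note that $\lambda|I|\leq1/\delta\leq C\min\{\delta,1\}$. In both cases, with $\widehat\delta_I:=\min\{\delta_I,1\}$, we have found
\begin{equation} \label{est:inside}
\mc E_I'\leq\omega_I\,\mc E_I+C\,\|Lv\|\,\mc E_I^{1/2}\,,\qquad\mbox{where }\ \omega_I\geq0\ \mbox{ and }\ \int_I\omega_I\leq C\,\widehat\delta_I\,.
\end{equation}

\smallbreak
\textit{(iii) Passing to the next interval.} Let $I$ and $I'$ meet at time $t_*$. We claim that
\begin{equation} \label{est:jump}
\mc E_{I'}(t_*)\leq\bigl(1+C\widehat\delta_I+C\widehat\delta_{I'}\bigr)\,\mc E_I(t_*)\,.
\end{equation}
If one of the two intervals is not good, this follows from (i). Assume that both are good, and mark with a prime the objects attached to $I'$. By Lemma \ref{l:elem}(iii),
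$$
(S^0_\alpha w,w)=\sum_\gamma(S^0_\alpha\phi'_\gamma w,\phi'_\gamma w)+O(\delta')\,\|w\|^2\qquad\mbox{for all }w\in L^2\,.
$$
Therefore
$$
\mc E_I(t_*)=\sum_{\alpha,\gamma}\bigl(S^0_\alpha\,\phi_\alpha\phi'_\gamma v,\phi_\alpha\phi'_\gamma v\bigr)+O(\delta+\delta')\,\|v\|^2\,.
$$
The same formula holds for $\mc E_{I'}(t_*)$, with $S'^{\,0}_\gamma$ in place of $S^0_\alpha$. If $\phi_\alpha\phi'_\gamma\neq0$, the two boxes have a common point, so
$|S^0_\alpha-S'^{\,0}_\gamma|\leq C(\delta+\delta')$ by \eqref{est:osc}. This proves \eqref{est:jump}.

\smallbreak
\textit{(iv) Conclusion.} We apply Gronwall's lemma to \eqref{est:inside} and \eqref{est:jump}. The amplification factor between two times $\tau<t$ is at most $\exp(C\sum\widehat\delta_I)$, where the sum runs over the intervals
which meet $[\tau,t]$. All of them but the first and the last are contained in $[\tau,t]$ and satisfy $\delta_I=\int_I\kappa$. So the sum is at most $2+\int_\tau^t\kappa$, and \eqref{est:main} follows.
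\end{proof}

Since $\kappa\geq1$, estimate \eqref{est:main} is also true for functions with spectrum in $B(0,2)$, as one sees by differentiating $\|v\|^2$. So it holds for all the dyadic blocks.

The hypotheses are invariant under time reversal. They also hold, with other constants, for
$\widetilde L:=\d_t+\sum_jA_j^*\d_j$ and its symmetrizer $S^{-1}$. Indeed, $S^{-1}$ is tame, because the inversion of matrices is the restriction to the convex set
$\{K_0^{-1}\Id\leq S\leq K_0\Id\}$ of a semialgebraic Lipschitz map.

\begin{proof}[Proof of Theorem \ref{th:Lip}]
Let $u\in L^\infty([0,T];L^2)$ solve $(C\!P)$. Then $\d_tu\in L^1([0,T];H^{-1})$, so $u_\nu:=\Delta_\nu u$ belongs to $W^{1,1}([0,T];L^2)$. It satisfies
$$
Lu_\nu=\Delta_\nu f+R_\nu\,,\qquad R_\nu:=\sum_j\Bigl([A_j,\Delta_\nu\d_j]u+\Delta_\nu\bigl((\d_jA_j)u\bigr)\Bigr)\,.
$$
By \eqref{est:CM}, $\sum_\nu\|R_\nu(t)\|^2\leq C\kappa(t)^2\|u(t)\|^2$. We apply Proposition \ref{p:block} to $u_\nu$, with $\lambda=2^\nu$, $\varrho=\mathsf d$ and $\eta=0$, and we take the $\ell^2$ norm in $\nu$.
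Minkowski's inequality gives \eqref{est:main} with $\|f\|+\kappa\|u\|$ in place of $\|Lu\|$, and Gronwall's lemma removes the extra term. This proves the estimate, and uniqueness.
The same argument gives $\sum_\nu\sup_t\|u_\nu(t)\|^2<\infty$, so $u\in\mc C([0,T];L^2)$.

The adjoint of $L$ is $L^*=-\widetilde L-\sum_j(\d_jA_j^*)$. By the backward estimate for $\widetilde L$ and Gronwall's lemma, $\sup_t\|v(t)\|\leq C_\kappa\|L^*v\|_{L^1L^2}$ for all test functions $v$ such that $v(T)=0$.
By the Hahn-Banach theorem, the functional $L^*v\mapsto(v(0),u_0)+\int_0^T(v,f)\,dt$ is represented by some $u\in L^\infty([0,T];L^2)$. This $u$ solves $(C\!P)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:LL}]
Constants may now depend on $s_0$ and $s$. For $\lambda=2^\nu$, hypothesis \eqref{hyp:LL} allows us to apply Proposition \ref{p:block} with
$$
\kappa=K_1\log(e+\lambda)\leq CK_1(1+\nu)\,,\qquad\varrho(z,z')=\kappa\,|z-z'|\,,\qquad\eta=\kappa/\lambda\,.
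$$
Let $s(t):=s-\beta t\in[s_0,s]$, and let $u$ be a solution for which $\|u(t)\|_{H^{s(t)}}$ is bounded. The products $A_j\d_ju$ make sense, since log-Lipschitz functions multiply $H^\sigma$ for $|\sigma|<1$.
We have $Lu_\nu=\Delta_\nu f+\sum_j[A_j,\Delta_\nu]\d_ju$, and
\begin{equation} \label{est:rem}
\bigl\|[A_j,\Delta_\nu]\d_ju_\mu\bigr\|\leq CK_1\bigl(1+\max\{\mu,\nu\}\bigr)\min\{1,2^{\mu-\nu}\}\,\|u_\mu\|\,.
\end{equation}
For $\mu\leq\nu+3$, this follows from the bound $\|[A_j,\Delta_\nu]\|\leq CK_1(1+\nu)2^{-\nu}$, which is read on the kernel. For $\mu>\nu+3$, we may replace $A_j$ by $A_j-\chi(2^{3-\mu}D)A_j$,
which is bounded by $CK_1(1+\mu)2^{-\mu}$.

Let us set
$$
X_\nu:=\sup_{t\leq T^*}2^{(1+\nu)s(t)}\|u_\nu(t)\|\,,\qquad
X^0_\nu:=2^{(1+\nu)s}\|\Delta_\nu u_0\|+\int_0^{T^*}2^{(1+\nu)s(\tau)}\|\Delta_\nu f(\tau)\|\,d\tau\,.
$$
Put $\veps:=\frac12\min\{s_0,1-s\}$ and $\beta':=\beta\log2-C'K_1$, with $C'$ large enough. If $\beta'>0$, Proposition \ref{p:block} and \eqref{est:rem} give
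$$
X_\nu\leq CX^0_\nu+CK_1\int_0^\infty(1+\nu)\,e^{-\beta'(1+\nu)\tau}d\tau\,\sum_\mu2^{-\veps|\mu-\nu|}X_\mu
=CX^0_\nu+\frac{CK_1}{\beta'}\sum_\mu2^{-\veps|\mu-\nu|}X_\mu\,.
$$
We choose $\beta/K_1$ so large that the last operator has norm at most $1/2$ on $\ell^\infty$ and on $\ell^2$. Since $X\in\ell^\infty$, iterating the inequality yields
$\|X\|_{\ell^2}\leq C\|X^0\|_{\ell^2}$. This proves \eqref{est:LL}, and uniqueness.

For the adjoint, $\widetilde L\Delta_\nu v=-\Delta_\nu L^*v+\sum_j[A_j^*,\Delta_\nu\d_j]v$. The terms $[A_j^*,\Delta_\nu\d_j]\Delta_\mu v$ satisfy \eqref{est:rem} with $2^{\nu-\mu}$ in place of $2^{\mu-\nu}$, for the same reasons.
The previous argument, run backwards from $T^*$, gives
$$
\sup_{t\leq T^*}\|v(t)\|_{H^{-s(t)}}\leq C\int_0^{T^*}\|L^*v(\tau)\|_{H^{-s(\tau)}}\,d\tau
$$
for test functions with $v(T^*)=0$, if $\beta/K_1$ is large enough. Existence follows by duality, as before.
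\end{proof}

\subsection{Definable families of systems}

\begin{proof}[Proof of Theorem \ref{th:family}]
Let $S$ be the given symmetrizer, and let $X:=P\times\Sph$. For $y=(p,\xi)\in X$, let $\mc A_y$ be the real vector space of the hermitian matrices $\Sigma$ such that $\Sigma A(p,\xi)$ is hermitian.
This is a definable family.

Fix $y_0\in X$, and replace the single space $\mc A_{y_0}$ by the point $\{S(y_0)\}$. The new family of affine spaces is still definable, and $S$ is a Lipschitz selection of it. By Theorem \ref{th:PR},
it has a definable Lipschitz selection. This selection equals $S(y_0)$ at $y_0$, so it is uniformly positive definite near $y_0$.

We cover $X$ by finitely many such neighbourhoods, and we glue the selections by a semialgebraic Lipschitz partition of unity. The result is a definable Lipschitz symmetrizer $\widetilde S(p,\xi)$.
Each of its real components $h$ extends to all $\zeta\in\R^n$ by the formula $\inf_{\xi\in\Sph}\bigl(h(p,\xi)+C|\zeta-\xi|\bigr)$. This gives a definable family of uniformly Lipschitz maps, indexed by $p\in P$.

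Thus $\widetilde S(p(t,x),\xi)$ is a tame symmetrizer for $L_p$, with structural data independent of the map $p$, and $\mathsf d(z,z')\leq C|p(z)-p(z')|$. Theorems \ref{th:Lip} and \ref{th:LL} apply.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{An application: quasilinear systems} \label{s:ql}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $\mc O\subset\R^m$ be an open set containing $0$, and let $A_j:\mc O\to\mc M_m(\R)$ be real analytic. We consider the system
\begin{equation} \label{eq:ql}
\d_tu+\sum_{j=1}^nA_j(u)\,\d_ju=0\,.
\end{equation}
We assume only that it has a symmetrizer $S(u,\xi)$ which is positive definite and locally Lipschitz continuous on $\mc O\times\Sph$.
The classical local theory of symmetric systems then carries over.

\begin{thm} \label{th:ql}
\begin{itemize}
\item[(i)] Let $u$ and $\widetilde u$ be Lipschitz solutions of \eqref{eq:ql} on $[0,T]\times\R^n$, with values in a compact subset of $\mc O$. Then, for a constant depending only on the system and on this subset,
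$$
\|u(t)-\widetilde u(t)\|\leq C\exp\Bigl(C\int_0^t\bigl(1+\|\nabla u\|_{L^\infty}+\|\nabla\widetilde u\|_{L^\infty}\bigr)d\tau\Bigr)\,\|u(0)-\widetilde u(0)\|\,.
$$
In particular, such solutions are determined by their initial data.
\item[(ii)] Let $s>n/2+1$, and let $u_0\in H^s$ take its values in a compact subset of $\mc O$. For some $T>0$, there is a solution $u\in\mc C([0,T];H^s)$ with datum $u_0$. It depends continuously on $u_0$.
\item[(iii)] If the lifespan $T_0$ of this solution is finite, then either $u$ leaves every compact subset of $\mc O$, or its Zygmund norm satisfies
$\int_0^{T_0}\|u(t)\|_{B^1_{\infty,\infty}}\,dt=+\infty$.
\end{itemize}
\end{thm}

\begin{proof}
Any compact subset of $\mc O$ lies in the interior of a finite union $P\subset\mc O$ of closed balls, to which Theorem \ref{th:family} applies. From there on, the argument follows the classical scheme of \cite{Kato}.

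(i) For $0<\veps\leq1$, the function $w:=(1+|\veps x|^2)^{-n}(u-\widetilde u)$ belongs to $L^\infty([0,T];L^2)$, and $|L_uw|\leq C(1+|\nabla\widetilde u|)\,|w|$. Moreover $|\d_tu|\leq C|\nabla u|$.
We apply \eqref{est:main} and Gronwall's lemma, and we let $\veps\to0$.

(ii) For $v\in H^s$ with values in $P$, set $\mc B_v:=\sum_j[\langle D\rangle^s,A_j(v)]\,\d_j\langle D\rangle^{-s}$. The Kato-Ponce inequality \cite{Ka-Po} and the composition estimates in $H^s$
(see \cite[Chapter 2]{B-C-D}) give
\begin{equation} \label{est:KP}
\bigl\|\mc B_v\langle D\rangle^su\bigr\|\leq C\bigl(\|\nabla v\|_{L^\infty}\|u\|_{H^s}+\|v\|_{H^s}\|\nabla u\|_{L^\infty}\bigr)\,.
\end{equation}
They also show that $v\mapsto\mc B_v\in\mc L(L^2)$ is Lipschitz continuous on bounded sets of $H^s$.

Let $\mc X$ be the set of the functions $v$ on $[0,T]$ such that $v(0)=u_0$, $\|v\|_{L^\infty H^s}\leq R$ and $\|\d_tv\|_{L^\infty H^{s-1}}\leq R'$. It is complete for the distance of $L^\infty L^2$.
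Its elements are Lipschitz continuous, and they take their values in $P$ if $T$ is small. The equation $L_vu=0$ is equivalent to $(L_v+\mc B_v)\langle D\rangle^su=0$.
By Theorem \ref{th:family} and Picard iteration, it has a unique solution $u\in\mc C([0,T];H^s)$ with datum $u_0$, and
$$
\|u\|_{L^\infty H^s}\leq C_1\,e^{C(R,R')T}\,\|u_0\|_{H^s}\,,
$$
where $C_1\geq1$ does not depend on $R$ and $R'$. We take $R=2C_1(1+\|u_0\|_{H^s})$, then $R'$ large in terms of $R$, and then $T$ small. In this way $v\mapsto u$ maps $\mc X$ into itself.
By \eqref{est:main}, it is a contraction for small $T$. Its fixed point is the solution.

Let $u_0^k\to u_0$ in $H^s$. For large $k$, the solutions $u^k$ are defined and bounded in $H^s$ on a common interval. By (i) and interpolation, they converge uniformly to $u$.
Set $w^k:=\langle D\rangle^su^k$ and $w:=\langle D\rangle^su$, and let $\widetilde w^k$ solve $L_{u^k}\widetilde w^k=-\mc B_uw$ with datum $w(0)$.

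By Friedrichs' lemma, the functions $w_\nu:=\chi(2^{-\nu}D)w$ satisfy $w_\nu\to w$ in $L^\infty L^2$ and $L_uw_\nu\to-\mc B_uw$ in $L^1L^2$. For fixed $\nu$, $(L_{u^k}-L_u)w_\nu\to0$ in $L^1L^2$.
Applying \eqref{est:main} to $\widetilde w^k-w_\nu$, we deduce that $\widetilde w^k\to w$ in $L^\infty L^2$. On the other hand,
$$
\|w^k(t)-\widetilde w^k(t)\|\leq C\,\|u_0^k-u_0\|_{H^s}+C\int_0^t\|w^k-w\|\,d\tau\,.
$$
Gronwall's lemma gives $w^k\to w$ in $L^\infty L^2$, which is the continuous dependence.

(iii) Suppose that $u$ stays in a compact subset of $\mc O$. By \eqref{est:main}, \eqref{est:KP} and Gronwall's lemma,
$$
\log\bigl(e+\|u(t)\|_{H^s}\bigr)\leq C+C\int_0^t\bigl(1+\|\nabla u\|_{L^\infty}\bigr)\,d\tau\,.
$$
Splitting $u$ into low and high frequencies, one has $\|\nabla u\|_{L^\infty}\leq C(1+\|u\|_{B^1_{\infty,\infty}})\log(e+\|u\|_{H^s})$.
So, if the Zygmund norm is integrable on $[0,T_0[\,$, then $u$ is bounded in $H^s$. By the proof of (ii), it extends beyond $T_0$.
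\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Appendix -- Proof of Lemma \ref{l:strat}}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We use three standard facts (see \cite[Chapters 3, 4 and 7]{vdD} and \cite[Section 4]{vdD-M}).
\begin{itemize}
\item Given finitely many definable sets and functions, and $r\in\N$, there is a finite decomposition into $\mc C^r$ cells which is compatible with the sets, and on whose cells the functions are $\mc C^r$.
\item The fibres of such a decomposition, over a fixed value of the first variables, form a decomposition into $\mc C^r$ cells.
\item If $X$ is definable and nonempty, then $\dim(\overline X\setminus X)<\dim X$.
\end{itemize}

Fix $q$. We claim that any definable set $X\subset\R^d$ of dimension at most $l$ is the union of finitely many definable graphs of dimension $l$ satisfying (b), and of a definable set of dimension less than $l$.
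For $l=0$ this is clear, so let $l\geq1$.

We may assume that $X$ is a $\mc C^1$ cell of dimension $l$. We split it according to which projection on $l$ of the coordinates has the largest Jacobian, in absolute value, on the tangent space.
Consider one of the pieces, and put those $l$ coordinates first. The projection has discrete fibres on this piece. Therefore, in a $\mc C^1$ cell decomposition of the piece, each cell of dimension $l$
is the graph of a map $\varphi$ over an open cell of $\R^l$. The entries of $\nabla\varphi$ are ratios of two of the Jacobians above, so they lie in $[-1,1]$. As $F_q$ is $1$-Lipschitz,
the first derivatives of $\Phi$ are bounded by a constant depending only on $d$.

We decompose the base again, and discard the cells of lower dimension. In this way we may assume that, on the base $U$, the map $\Phi$ is of class $\mc C^{k+1}$ and each partial derivative of order at most $k+1$
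of each of its components has constant sign (possibly zero).

We now prove the bounds in (b) by induction on $|\alpha|$, with the convexity argument of Gromov used in \cite{K-P}. Let $h$ be a component of $\d^\alpha\Phi$, with $1\leq|\alpha|<k$, and let $B(\zeta',r)\subset U$.
By induction, $|h|\leq Cr^{1-|\alpha|}$ on the closed ball of centre $\zeta'$ and radius $r/2$. On each coordinate segment through $\zeta'$, the function $h$ is convex or concave. Hence
$|\d_ih(\zeta')|\leq(4/r)\,Cr^{1-|\alpha|}$. This proves the claim, with $C_0$ depending only on $d$ and $k$.

We apply the claim to $X_d:=\R^d$, and then successively to sets $X_{d-1},\ldots,X_0$. Here $X_{l-1}$ is the union of the part of $X_l$ not covered by the graphs $V$ of dimension $l$, and of the sets $\overline V\setminus V$.
It is definable, and its dimension is at most $l-1$. Listing all the graphs by nondecreasing dimension, we obtain a covering of $\R^d$ which satisfies (a) and (b).

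Finally, tangent spaces, partial derivatives and closures of the members of a definable family form definable families. So each of the finitely many cell decompositions above can be performed for all $q$ at once,
with $q$ among the first variables. The number of graphs is then bounded independently of $q$. \qed

\end{document}
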